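\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\step}[1]{\bigskip{\bf #1}\ }
\newtheorem{theorem}{Theorem}

\title{On the singular sets of elliptic systems in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which subsets of $\Rd$, $d>2$, are singular for an elliptic system. We prove that a compact set $K$ is the singular set of a minimizer of a smooth uniformly convex functional $\int F(\nabla u)$, with $|\nabla u|$ comparable to $\dist(\cdot,K)^{-\gamma}$, if and only if $K$ has Assouad dimension less than $d-2-2\gamma$ and displays only polynomially many patterns at each scale. An obstruction of the second kind persists when no rate is prescribed: some compact sets of dimension zero lie in the singular set of no minimizer. For linear systems with measurable coefficients only size matters: a set consists of poles at which some system has no Green function if and only if its Hausdorff dimension is less than $d-2$.
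\end{abstract}

This paper takes up the work of A.~Giunti and F.~Otto \cite{GO} on the points at which an elliptic system in $\Rd$, $d>2$, is singular. We consider two types of systems for maps with values in $\R^m$, where $m$ is arbitrary. The first is the linear system $-\nabla\cdot a\nabla u=0$, with $a$ measurable, symmetric and such that, for some $\lambda>0$,
\begin{equation}\label{ell}
\lambda|\zeta|^2\leq\zeta\cdot a(x)\zeta\leq|\zeta|^2\qquad\text{for all }x\in\Rd,\ \zeta\in\R^{m\times d}.
\end{equation}
The second is the system of Hilbert's nineteenth problem,
\begin{equation}\label{EL}
-\nabla\cdot DF(\nabla u)=0,
\end{equation}
where $F\in C^\infty(\R^{m\times d})$ and $D^2F$ obeys the bounds \eqref{ell} everywhere. We call such $a$ and $F$ \emph{admissible}. By convexity, the $H^1_{loc}$-solutions of \eqref{EL} are the local minimizers of $\int F(\nabla u)$. Their derivatives solve a system of the first type.

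\medskip

For the linear system, the Green function was constructed at almost every pole in \cite{CGO}. By \cite{GO}, the remaining poles have zero $p$-capacity for some $p>2$, and hence Hausdorff dimension less than $d-2$. The same bound is classical for the set $\Sing(u)$ of points near which a minimizer $u$ is not smooth \cite{Gia,Min}. For quasiconvex integrands, a bound below $d$ was obtained recently in \cite{DFKMS}. We are concerned with the converse question of which sets actually occur.

\medskip

For linear systems, De Giorgi's example \cite{DG} yields an exceptional set of dimension $d-3$, as observed in \cite{GO}. Solutions with large sets of discontinuities are built in \cite{Sou,JMS} and, for quasilinear systems, in \cite{Maly}. Singular minimizers for admissible $F$ are due to Ne\v{c}as \cite{Nec}, \v{S}ver\'ak and Yan \cite{SY1,SY2}, and Mooney and Savin \cite{MS}; see \cite{BS,GT} for recent examples in related settings. They are singular at a point or, after adding variables, on an affine subspace. Fractal singular sets are known for integrands that depend on $x$ and violate the standard growth conditions \cite{Davie,FMM}. We know of no earlier result showing that a compact set of small dimension cannot be singular for \eqref{EL}.

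\medskip

We show that the two types of systems behave differently. For linear systems, every set allowed by \cite{GO} is exceptional. For \eqref{EL} there is a further obstruction, which is unrelated to size. The \emph{difference} of two minimizers satisfies Caccioppoli's inequality, and this leaves room for only polynomially many minimizers at a given precision. Since all translates of $u$ are minimizers, $\Sing(u)$ must repeat itself. Our main result is that, among minimizers with a power rate of blow-up, size and repetition are the only obstructions.

\medskip

We use several known ideas. The counting of minimizers adapts the smoothing argument for attractors \cite{EMZ} and is related to \cite{CM,CGO}. The passage from a null Lagrangian to a convex integrand is the method of \cite{SY1}. In the linear construction, the decomposition along level sets of a maximal function is modelled on \cite{CLMS,Semmes}, and the coefficients are recovered from a solution and its flux as in \cite{Sou,JMS}. The combination of a weak-$L^1$ bound with positivity comes from \cite{DPR}; see \cite{BW} for a quantitative version and \cite[Section 4.1]{Chord} for a similar duality argument.

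\bigskip

{\bf Notation and previous results.} Points of $\Rd$ are measured in the maximum norm, and all other vectors and matrices in the Euclidean norm. We set $Q_r(x):=x+(-r,r)^d$ and $Q_r:=Q_r(0)$, and $\M$ is the centered maximal operator over these cubes. The symbols $\lesssim,\gtrsim,\approx$ hide constants whose dependence is specified in each step. The Assouad dimension $\dim_AK$ is the infimum of all $s$ such that $K\cap Q_R(x)$ can be covered by $C_s(R/r)^s$ cubes of side $r$, for all $x$ and $r<R$.

We use three standard facts on minimizers \cite{Gia,DuGr}. The constants, and the exponent $p>2$, depend only on $d,m,\lambda$. If $u,v$ solve \eqref{EL} in $Q_{2r}$ and $c\in\R^m$, then
\begin{align}
\|\nabla(u-v)\|_{L^2(Q_r)}&\lesssim r^{-1}\|u-v-c\|_{L^2(Q_{2r})},\label{cacc}\\
\Bigl(\fint_{Q_r}|\nabla^2u|^p\Bigr)^{\frac1p}&\lesssim r^{-1}\Bigl(\fint_{Q_{2r}}|\nabla u|^2\Bigr)^{\frac12}.\label{meyers}
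\end{align}
Moreover, with $e_u(x,r):=\inf_{\xi}(\fint_{Q_r(x)}|\nabla u-\xi|^2)^{1/2}$,
\begin{equation}\label{crit}
\liminf_{r\downarrow0}e_u(x,r)=0\ \text{ and }\ \limsup_{r\downarrow0}\Bigl|\fint_{Q_r(x)}\nabla u\Bigr|<\infty\quad\Longrightarrow\quad x\notin\Sing(u).
\end{equation}
Note that $u(x+r\,\cdot)/(rH)$ is a minimizer for $H^{-2}F(H\,\cdot)$. This integrand is admissible with the same $\lambda$ and does not depend on $x$ or $r$.

\section{Main results}

The \emph{view} of a compact set $K$ at the point $x$ and the scale $r$ is the function
\[
K_{x,r}(z):=\min\{1,\ r^{-1}\dist(x+rz,K)\},\qquad z\in[0,1]^d.
\]
We say that $K$ has \emph{polynomial complexity} if there is a $C$ such that, for all $r>0$ and $0<\delta\leq\frac12$, the family $\{K_{x,r}:x\in\Rd\}$ is covered by $\delta^{-C}$ balls of radius $\delta$ in the supremum norm. The balls may depend on $r$.

\begin{theorem}\label{t1}
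Let $K\subset\Rd$ be compact and non-empty, and let $\gamma>0$. The following are equivalent:
\begin{itemize}
\item[(a)] There exist $m$, an admissible $F$ and a minimizer $u$, defined in a neighbourhood of $K$, such that $\Sing(u)=K$ and
\begin{equation}\label{rate}
C^{-1}\dist(\cdot,K)^{-\gamma}\leq|\nabla u|\leq C\dist(\cdot,K)^{-\gamma}\qquad\text{near }K.
\end{equation}
\item[(b)] $\dim_AK<d-2-2\gamma$, and $K$ has polynomial complexity.
\end{itemize}
If (b) holds, $u$ may be taken to be a minimizer in all of $\Rd$.
\end{theorem}

For example, let $K$ be self-similar with disjoint pieces. Each non-constant view at a small scale is the truncated distance to $S(K)$, with $S$ in a bounded family of affine maps. Hence $K$ has polynomial complexity, and it is a singular set as soon as its dimension is below $d-2$. In particular the classical bound cannot be improved.

Without \eqref{rate} we do not have a complete classification. However, repetition remains necessary, and this rules out random sets.

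\begin{theorem}\label{t2}
Let $Z:=B([0,1])$ be the path of a Brownian motion $B$ in $\Rd$. Almost surely, there is a compact set $K\subset Z$ of Minkowski dimension zero, carrying a probability measure $\mu$, such that the following holds simultaneously for all $m$, all admissible $F$ and all minimizers $u$ on open subsets of $\Rd$:
\begin{itemize}
\item[(a)] $\dim_H(Z\cap\Sing(u))\leq2-\eps$ for some $\eps=\eps(d,m,\lambda)>0$. If $u$ is locally Lipschitz, this dimension is zero.
\item[(b)] $\mu(\Sing(u))=0$. In particular, $K$ is not contained in a countable union of singular sets.
\end{itemize}
\end{theorem}

We stress that $F$ and $u$ may depend on the path, and that $\dim_HZ=2$ is below $d-2$ once $d\geq5$.

For the linear system, let $\Sigma(a)$ be the set of poles $y$ at which not even a local Green function exists. That is, for no $r>0$ is there a matrix field $G\in W^{1,1}(Q_r(y))\cap H^1_{loc}(Q_r(y)\setminus\{y\})$ with $-\nabla\cdot a\nabla G=\delta_y\,\mathrm{id}$. This set is contained in the exceptional set of \cite[Theorem 1]{GO}, to which we prove the following converse.

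\begin{theorem}\label{t3}
Let $E\subset\Rd$.
\begin{itemize}
\item[(a)] We have $E\subset\Sigma(a)$ for some admissible $a$ if and only if $\dim_HE<d-2$. One may take $m=m(d)$ and, if $E$ is closed, $\Sigma(a)=E$.
\item[(b)] A closed set $E$ is the singular set of an $H^1_{loc}(\Rd)$-solution of a system $-\nabla\cdot b(u)\nabla u=0$, with $b$ smooth and obeying the bounds \eqref{ell}, if and only if $\dim_HE<d-2$.
\end{itemize}
\end{theorem}

\section{Proofs}

\noindent{\it Proof of Theorem \ref{t1}.} The proof has six steps. In Step 1 we count minimizers, and in Step 2 we deduce that (a) implies (b). For the converse, Step 3 provides a building block and Step 4 encodes $K$ in finitely many real parameters. These are combined into $u$ in Step 5, and $F$ is constructed in Step 6. Throughout, $\varrho:=\dist(\cdot,K)$.

\step{Step 1. Counting minimizers.} We claim that for each $q>0$ there is $C=C(d,m,\lambda,q)$ with the following property. Let $F$ be admissible and $\delta=2^{-j}$, $j\geq4$. Then the minimizers in $Q_{1/\delta}$ with $\fint_{Q_{1/\delta}}|\nabla v|^2\leq1$ split into at most $\delta^{-C}$ classes, within each of which
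\begin{equation}\label{classes}
\|\nabla v-\nabla v'\|_{L^2(Q_8)}\leq\delta^q.
\end{equation}

Consider a set of minimizers of diameter at most $\Delta$ for the seminorm $\|\nabla\cdot\|_{L^2(Q_{2r})}$, and subtract from each its mean on $Q_{2r}$. By Rellich's theorem and scaling, the set splits into $N(\eta,d,m)$ parts of diameter at most $\eta r\Delta$ in $L^2(Q_{2r})$. By \eqref{cacc}, each part has diameter $\lesssim\eta\Delta$ for $\|\nabla\cdot\|_{L^2(Q_r)}$. We apply this $j-3$ times, starting from $\Delta=2(2/\delta)^{d/2}$. The claim follows for $\eta$ small in terms of $d,m,\lambda,q$.

\step{Step 2. Necessity.} Here constants may depend on $u,K,\gamma$. Let \eqref{rate} hold on $\{\varrho\leq R_0\}$; note that it forces $|K|=0$. Take $x\in K$, $R\leq R_0/8$ and $z\in Q_R(x)$ with $t:=\varrho(z)>0$. By \eqref{rate}, $|\nabla u|\leq Ct^{-\gamma}$ on $Q_{t/2}(z)$, while $|\nabla u|\geq2Ct^{-\gamma}$ on a cube of side $\approx t$ around a point of $K$ nearest to $z$. Poincar\'e's inequality gives
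\[
t^{-1-\gamma}\lesssim\fint_{Q_{2t}(z)}|\nabla^2u|\leq\M(1_{Q_{3R}(x)}|\nabla^2u|)(z).
\]
Set $\Psi(R):=(\fint_{Q_R(x)}(R/\varrho)^{2\gamma})^{1/2}$. By Jensen's inequality, the maximal theorem and \eqref{meyers},
\begin{equation}\label{aikawa}
\Psi(R)^{1+\frac1\gamma}\leq\Bigl(\fint_{Q_R(x)}(R/\varrho)^{p(1+\gamma)}\Bigr)^{\frac1p}\lesssim\Psi(8R).
\end{equation}
We have $\Psi\lesssim1$ on $[R_0/8,R_0]$, so by induction $\Psi\lesssim1$ on $(0,R_0]$, uniformly in $x$. Thus the middle term of \eqref{aikawa} is bounded. Consequently a $t$-separated subset of $K\cap Q_{R/2}(x)$ has $\lesssim(R/t)^{d-p(1+\gamma)}$ elements, and $\dim_AK\leq d-p(1+\gamma)<d-2-2\gamma$.

To count views, it suffices to consider small dyadic $\delta$ and points with $\varrho(x)<2r$, since otherwise $K_{x,r}\equiv1$. If $r\geq\delta R_0/2$, then $\lesssim\delta^{-2d}$ balls suffice, because $x\mapsto K_{x,r}$ is $r^{-1}$-Lipschitz. If $r<\delta R_0/2$, the bound on $\Psi$ gives $\fint_{Q_{r/\delta}(x)}|\nabla u|^2\leq H^2$ with $H:=Cr^{-\gamma}$. Step 1 with $q=d$ therefore applies to the maps $v_x:=u(x+r\,\cdot)/(rH)$. They satisfy $|\nabla v_x|\approx\dist(\cdot,K^x)^{-\gamma}$, where $K^x:=(K-x)/r$.

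Let $v_x$ and $v_{x'}$ belong to the same class. If some $z\in K^x\cap Q_3$ had $\dist(z,K^{x'})>\delta$, then $|\nabla v_x|\geq|\nabla v_{x'}|+1$ on a cube of side $\approx\delta$ around $z$. This contradicts \eqref{classes} for small $\delta$. By symmetry, $\|K_{x,r}-K_{x',r}\|_\infty\leq\delta$. This proves (b).

\step{Step 3. A building block.} From now on we assume (b) and fix $s$ with $\dim_AK<s<d-2-2\gamma$. Let $M$ be a large multiple of $4$, to be fixed in Step 5. In Steps 3--5, only constants with the subscript $M$ depend on $M$.

We call a symmetric bilinear form $L$ on matrices \emph{null} if $L(\xi):=L(\xi,\xi)$ is a linear combination of $2\times2$ minors. In this case $\nabla\cdot DL(\nabla u)=0$ for every $u\in H^1_{loc}$.

Choose a complex function $\beta$ without zeros in $[-1,1]^d$ and with $\hat\beta\in C_0^\infty(\Rd\setminus\{0\})$; a narrow bump $\hat\beta$ around a unit vector will do. Let $\chi\in C^\infty_0(Q_{1/4})$ equal $1$ on $Q_{1/8}$, and set
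\[
\phi(z):=\beta(z)(1,z)\in\mathbb C^{d+1}\cong\R^{2d+2},\qquad\psi(x):=\chi(x)\phi(Mx).
\]
If $|x|\leq1/M$ and $\psi(x)-\psi(y)=(\zeta_0,\zeta)$, then $\zeta-\zeta_0My=\beta(Mx)M(x-y)$. Hence
\begin{equation}\label{psi}
|\psi(x)|\gtrsim1,\qquad|\psi(x)-\psi(y)|\gtrsim\min\{1,M|x-y|\}\qquad\text{for }|x|\leq1/M,\ y\in\Rd.
\end{equation}
We claim that there are a vector-valued $w\in C^\infty_0(Q_{1/4})$ and a null form $L_1$ such that
\begin{equation}\label{block}
L_1(\nabla w(x),\nabla w(y))=\psi(x)\cdot\psi(y)+R(x,y),\qquad\|R\|_{C^2}\lesssim M^{2-d}.
\end{equation}

For a field $\Phi_{ij}(x,y)$ that is antisymmetric in $i,j$, write $\mathcal D\Phi:=\sum_{i,j}\partial_{x_i}\partial_{y_j}\Phi_{ij}$. We first solve $\mathcal D\Phi=\phi(x)\cdot\phi(y)$. Let $\varphi(y)=\int e^{\mathrm i\eta\cdot y}\hat\varphi(\eta)\,d\eta$ be a real component of $\phi$, so that $\hat\varphi\in C^\infty_0(\Rd\setminus\{0\})$. Split $x=x^\parallel+x^\perp$ into its parts parallel and orthogonal to $\eta$, and put
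\[
V(x,\eta):=x^\perp\int_0^1\varphi(x^\parallel+tx^\perp)\,t^{d-2}\,dt,\qquad
\Phi_{ij}(x,y):=\sum_\varphi\mathrm{Re}\int e^{\mathrm i\eta\cdot y}\,\frac{V_i\eta_j-V_j\eta_i}{\mathrm i\,\eta\cdot\eta}\,\hat\varphi(\eta)\,d\eta.
\]
Since $V\cdot\eta=0$ and $\nabla_x\cdot V=\varphi$, we have $\mathcal D\Phi=\phi(x)\cdot\phi(y)$. Every Schwartz function $f$ satisfies
\[
\int_0^1|f(x^\parallel+tx^\perp)|\,t^{d-2}\,dt\lesssim(1+|x|)^{1-d}(1+|x^\parallel|)^{-2}.
\]
On the support of $\hat\varphi$ this gives $|\nabla_x^k\nabla_\eta^lV|\lesssim_{k,l}(1+|x|)^{2-d+l}(1+|x^\parallel|)^{-2}$. The integral in $\eta$ of the last factor over that support is $\lesssim(1+|x|)^{-1}$. We estimate $\Phi$ once directly and once after $d-1$ integrations by parts in $\eta$, and obtain
\[
|\nabla^k_{x,y}\Phi(x,y)|\lesssim_k(1+|x|+|y|)^{1-d}\qquad\text{for all }k\geq0.
\]

Now let $\Phi^M:=M^{-2}\chi(x)\chi(y)\Phi(Mx,My)$. The difference $\mathcal D\Phi^M-\psi(x)\cdot\psi(y)$ is supported in $\{|x|+|y|\geq\frac18\}$, and each of its terms contains at most one derivative of $\Phi$. Its $C^2$-norm is thus $\lesssim M^{-2}M^3M^{1-d}=M^{2-d}$. We approximate $\Phi^M$ in $C^4$ by an antisymmetric field whose entries are finite sums of products $f(x)g(y)$ with $f,g\in C^\infty_0(Q_{1/4})$. Applied to this field, $\mathcal D$ gives a finite sum of terms $\partial_if(x)\partial_jg(y)-\partial_jf(x)\partial_ig(y)$. Taking all these $f,g$ as the components of $w$ and symmetrizing in $x,y$, we obtain \eqref{block}.

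\step{Step 4. Encoding $K$.} For $k\in\Z$ let $r_k:=M^{-k}$. A \emph{$k$-cube} is a set $P=x_P+r_k[0,1)^d$ with $x_P\in r_k\Zd$. We construct a family of \emph{marked} cubes, and maps $\theta_k$ from $\Rd$ to a Euclidean space that does not depend on $k$, with $|\theta_k|\lesssim1$. Writing
\[
\Delta_k(x,h):=|\theta_k(x+h)-\theta_k(x)|\qquad\text{for }h\in r_k\Zd,
\]
they will have the following properties, with some $0<c_0<1$ independent of $M$:
\begin{itemize}
\item[(i)] A $k$-cube $P$ is marked if $\varrho(x_P)\leq2r_k$, and unmarked if $\varrho(x_P)>4r_k$.
\item[(ii)] $\Delta_k(x,h)\approx\Delta_{k+1}(x',h)$ whenever $h\in r_k\Zd$ and $|x-x'|\leq r_k$.
\item[(iii)] If $\Delta_k(x,h)\leq c_0$, then $h\in r_{k-1}\Zd$, and the $k$-cubes containing $x$ and $x+h$ are both marked or both unmarked.
\end{itemize}
The idea is to store views of $K$ at a hierarchy of precisions. A view is switched on or off only while it is determined by a more precise one.

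\smallskip

\emph{Labels.} For $i\geq0$ let $\ell_i:=8^i$ and $\eps_i:=M^{-4\ell_i}$. For $n\in\ell_i\Z$, fix an $\eps_i$-net $\mathcal N_{i,n}$ of the views at scale $r_n$ with at most $M^{4C\ell_i}$ elements. We identify these elements with points at mutual distance at least $2^{-\ell_i}$ in the unit ball of a Euclidean space. By a volume count, one space of dimension at least $4C\log_2M$ serves for all $i,n$. This is the only use of polynomial complexity.

An \emph{item} is a pair $(i,P)$, where $P$ is an $n$-cube with $n\in\ell_i\Z$. Its \emph{successor} is $(i+1,P^+)$, where $P^+\supset P$ is the $n^+$-cube with $n^+\in\ell_{i+1}\Z$ and $2\ell_{i+1}\leq n-n^+<3\ell_{i+1}$. We want to attach to each item a label $\mu(i,P)\in\mathcal N_{i,n}$ such that
\begin{gather}
\|\mu(i,P)-K_{x_P,r_n}\|_\infty\leq2\eps_i,\label{L1}\\
\mu(i,P)\text{ is a function of $i$, $n$, $\mu(i+1,P^+)$ and the position of $P$ in $P^+$.}\label{L2}
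\end{gather}
Given $\mu(i+1,P^+)$ satisfying \eqref{L1}, restrict it to the subcube corresponding to $P$, magnify its graph by $M^{n-n^+}$ and truncate it at $1$. The result is within $2M^{3\ell_{i+1}}\eps_{i+1}\leq\eps_i/2$ of $K_{x_P,r_n}$. Let $\mu(i,P)$ be the first nearest element of $\mathcal N_{i,n}$ in a fixed ordering; it satisfies \eqref{L1}. We start this rule from nearest elements at $i=I$ and let $I\to\infty$. There are countably many items, each with finitely many possible labels, so a diagonal subsequence yields \eqref{L1} and \eqref{L2} for all of them.

Let $P'$ be a $k$-cube and $P\supset P'$ a $(k-2)$-cube. We mark $P'$ if the function $\mu(0,P)$ is at most $3M^{-2}$ at the point corresponding to $x_{P'}$. Then (i) follows from \eqref{L1}.

\smallskip

\emph{Definition of $\theta_k$.} For an item $(i,P)$ as above, with $\ell:=\ell_i$, put
\[
\tau:=\max\Bigl\{\dist\Bigl(\frac{k-n}{\ell},[2,4]\Bigr),\ \frac{\dist(x,P)}{r_n}\Bigr\}.
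\]
The item is \emph{alive} at $(k,x)$ if $\tau<1$. Its \emph{weight} is then $2^{-\ell(10+80\tau)}$, and otherwise $0$. Its \emph{slot} is the triple $(i\bmod2,\ n/\ell\bmod4,\ x_P/r_n\bmod4)$. For each $i$, a slot contains at most one item alive at $(k,x)$.

The vector $\theta_k(x)$ has one block for each slot, namely the sum of weight times label over the items in that slot. It has one further block $\sum_{t\geq0}4^{-t}\mathbf e_{k-t}(x)$. Here $\mathbf e_n(x)$ is the basis vector of $\R^{M^d}$ indicating the position of the $n$-cube containing $x$ within its $(n-1)$-cube. Clearly $|\theta_k|\lesssim1$.

Fix $h\in r_k\Zd\setminus\{0\}$, and let $\nu$ be the largest $t$ with $h\in r_{k-t}\Zd$. The last block contributes $\approx4^{-\nu}$ to $\Delta_k(x,h)$. Call $(i,P)$ \emph{aligned} if $h\in r_{n-1}\Zd$. In this case $(i,P+h)$ has the same slot, and its weight at $(k,x+h)$ is that of $(i,P)$ at $(k,x)$. We call this weight times $|\mu(i,P+h)-\mu(i,P)|$ the \emph{discrepancy} of the item.

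An item that is alive but not aligned has $\nu<5\ell_i$. All such items together therefore contribute $\lesssim4^{-\nu}$. A non-zero discrepancy lies between $2^{-91\ell_i}$ and $2^{1-10\ell_i}$. Within a slot the values of $\ell_i$ increase by a factor of at least $64$, so the first non-zero discrepancy exceeds twice the sum of the later ones. We conclude that
\begin{equation}\label{max}
\Delta_k(x,h)\approx4^{-\nu}+\text{the largest discrepancy at }(k,x).
\end{equation}
If this is small, then $\nu\geq3$. The item $(0,P)$, with $P\ni x$ a $(k-2)$-cube, is then aligned and has weight $2^{-10}$, so it must have the same label as $(0,P+h)$. This proves (iii).

For (ii), pass from $(k,x)$ to $(k+1,x')$. Then $\nu$ increases by one and the aligned items remain the same. Consider an aligned item with $\mu(i,P+h)\neq\mu(i,P)$ that is alive at one of the two points at least. It has $\ell\leq k-n<5\ell$, so $\tau$ changes by at most $\max\{1/\ell,M^{-\ell}\}=1/\ell$. If it is alive at both points, its two discrepancies are comparable.

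If it is alive at only one, then $\tau\geq1-1/\ell$ there, and its discrepancy is $\lesssim2^{-90\ell}$. At both points its successor has $\tau\leq2M^{-2\ell_{i+1}}\leq1/\ell_{i+1}$, hence weight $\gtrsim2^{-80\ell}$. If the successor is not aligned, then $4^{-\nu}\geq4^{-5\ell_{i+1}}=2^{-80\ell}$. If it is aligned, then $\mu(i+1,P^++h)\neq\mu(i+1,P^+)$ by \eqref{L2}, and its discrepancy is $\gtrsim2^{-88\ell}$. In either case the right-hand side of \eqref{max} is $\gtrsim2^{-90\ell}$ at both points. This proves (ii).

\step{Step 5. Construction of $u$.} We construct $u\in H^1_{loc}(\Rd)$, smooth outside $K$ and satisfying \eqref{rate}, and a null form $L$ such that
\begin{equation}\label{secant}
L(\nabla u(x)-\nabla u(y))\geq c_M|\nabla u(x)-\nabla u(y)|^2\qquad\text{for all }x,y\notin K.
\end{equation}
Let $k\geq0$. For a $(k+1)$-cube $P$, put $\vartheta_P:=(1,\theta_{k+1}(x_P))$ if $P$ is marked, and $\vartheta_P:=0$ otherwise. The \emph{colour} of $P$ is its position in its $k$-cube. Let $u_k$ be the map that has, for each colour, the block
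\[
\sum_{P\text{ of this colour}}\vartheta_P\otimes r_k\,w\Bigl(\frac{x-x_P}{r_k}\Bigr).
\]
The terms of this sum have disjoint supports, and by (i) $u_k$ is supported in $\{\varrho<r_k\}$. Let $L_2$ be the sum of copies of $L_1$, one for each colour and each coordinate of $\vartheta_P$.

For $x,y\in\Rd$ define $\xi_k:=\nabla u_k(x)-\nabla u_k(y)$ and
\[
\omega_k:=\min_{h\in r_k\Zd}\bigl(r_k^{-1}|y-x-h|+\Delta_k(x,h)\bigr)\lesssim1.
\]
We claim that
\begin{gather}
\omega_k\lesssim\omega_{k+1},\qquad|\xi_k|\leq C_M\,\omega_k,\label{G1}\\
L_2(\xi_k)\geq c\,1_{\{\varrho(x)\leq r_{k+1}\}}\,\omega_{k+1}^2-CM^{s+2-d}\,\omega_k^2.\label{G2}
\end{gather}
The first inequality is trivial if $\omega_{k+1}>c_0$. Otherwise the optimal $h$ for $\omega_{k+1}$ lies in $r_k\Zd$ by (iii), and we use (ii).

Fix a colour. Let $P,P'$ be the cubes of this colour for which $z:=(x-x_P)/r_k$ and $z':=(y-x_{P'})/r_k$ lie in $[-\frac12,\frac12)^d$. The corresponding block of $\xi_k$ is $\vartheta_P\otimes\nabla w(z)-\vartheta_{P'}\otimes\nabla w(z')$. By \eqref{block} it contributes $T^2+\mathcal E$ to $L_2(\xi_k)$, where
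\begin{align*}
T&:=|\vartheta_P\otimes\psi(z)-\vartheta_{P'}\otimes\psi(z')|,\\
\mathcal E&:=|\vartheta_P|^2R(z,z)-2\,\vartheta_P\cdot\vartheta_{P'}R(z,z')+|\vartheta_{P'}|^2R(z',z').
\end{align*}
We check that the block is at most $C_M\omega_k$ and that $|\mathcal E|\lesssim M^{2-d}\omega_k^2$. This is clear if $\omega_k$ exceeds a small constant, or if neither $z$ nor $z'$ lies in $Q_{1/4}$. In the remaining case $P'=P+h$ with the optimal $h$, and $|z-z'|\leq\omega_k$. By (ii), $\Delta_{k+1}(x_P,h)\lesssim\omega_k$, and so (iii) gives $|\vartheta_P-\vartheta_{P'}|\lesssim\omega_k$. Both bounds follow, since $\mathcal E$ is a mixed second difference of the symmetric function $\vartheta\cdot\vartheta'R(z,z')$ of $(\vartheta,z)$ and $(\vartheta',z')$. By (i) and $\dim_AK<s$, there are $\lesssim M^s$ colours for which $P$ or $P'$ is marked. This yields \eqref{G1} and the negative term in \eqref{G2}.

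Now let $\varrho(x)\leq r_{k+1}$, and take the colour of the $(k+1)$-cube $P\ni x$. This cube is marked and $|z|\leq1/M$. If $P'$ is unmarked, then $T\gtrsim1\gtrsim\omega_{k+1}$ by \eqref{psi}. If $P'$ is marked, let $h:=x_{P'}-x_P\in r_k\Zd$. The first coordinate of $\vartheta$ and \eqref{psi} give
\[
T\geq|\psi(z)-\psi(z')|\gtrsim\min\{1,\ r_{k+1}^{-1}|y-x-h|\}.
\]
The other coordinates give $\Delta_{k+1}(x_P,h)\,|\psi(z)|\leq T+C|\psi(z)-\psi(z')|\lesssim T$. By (ii), $\Delta_{k+1}(x,h)\approx\Delta_{k+1}(x_P,h)$. So again $T\gtrsim\omega_{k+1}$, which proves \eqref{G2}.

\smallskip

Let $u_*$ have the components $\frac12x_i^2$ and $x_ix_{i+1}$, for $i\in\Z/d\Z$. Let $L_*$ be the sum over $i$ of the minors formed by these two rows and the columns $i,i+1$. Then $\xi_*:=\nabla u_*(x)-\nabla u_*(y)$ satisfies $L_*(\xi_*)=\sum_i(x_i-y_i)^2\approx|\xi_*|^2$, and $L_*(\xi_*)\geq\omega_0^2$. For a large integer $N$ we define
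\[
u:=\Bigl(u_*,\ \Bigl(\sum_{k\geq0,\ k\equiv i\bmod N}M^{\gamma k}u_k\Bigr)_{i=1,\dots,N}\Bigr),
\]
and let $L$ be the sum of $L_*$ and $N$ copies of $L_2$. The series are locally finite outside $K$. They converge in $H^1$, because $|\{\varrho<r_k\}|\lesssim r_k^{d-s}$ and $2\gamma<d-s$.

To prove \eqref{secant}, assume $0<\varrho(x)\leq\varrho(y)$ and write $\xi:=\nabla u(x)-\nabla u(y)$. If $\varrho(x)>1$, only $u_*$ contributes. Otherwise define $\kappa\geq0$ by $r_{\kappa+1}<\varrho(x)\leq r_\kappa$, so that $\xi_k=0$ for $k>\kappa$. For large $M$, \eqref{G1} shows that $b_k:=M^{\gamma k}\omega_k$ satisfies $b_k\leq\frac12b_{k+1}$. The terms of $L(\xi)$ that couple two levels $l\leq k-N$ thus add up to at most $C_M2^{-N}b_\kappa^2$ in absolute value. For the other terms we use \eqref{G2}. We keep its positive part for $k=\kappa-1$, or half of $L_*(\xi_*)$ if $\kappa=0$. This gives
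\[
L(\xi)\geq c|\xi_*|^2+\bigl(cM^{-2\gamma}-CM^{s+2-d}-C_M2^{-N}\bigr)b_\kappa^2.
\]
Since $s+2-d<-2\gamma$, we may fix $M$ and then $N$ so that the bracket is positive. As $|\xi|\leq|\xi_*|+C_Mb_\kappa$, this proves \eqref{secant}. It also shows that $|\xi|\geq c_Mb_\kappa$.

Finally, fix $y$ with $\varrho(y)>10$. The $\kappa$-cube containing $x$ is marked and those near $y$ are not, so $\omega_\kappa\geq c_0$ by (iii). Hence $|\nabla u(x)|$ is comparable to $M^{\gamma\kappa}$ for $x$ near $K$, which is \eqref{rate}.

\step{Step 6. Construction of $F$.} Constants may now depend on $u$ and $L$. The set $\Gamma:=\nabla u(\Rd\setminus K)$ is a smooth submanifold, being a graph over the injective linear map $\nabla u_*$. It is closed by \eqref{rate}. By \eqref{secant}, $L(\xi-\xi')\geq2c|\xi-\xi'|^2$ for $\xi,\xi'\in\Gamma$, and hence $L(\zeta)\geq2c|\zeta|^2$ for tangent vectors $\zeta$.

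We use the following theorem from \cite{AM}. Suppose that a $1$-jet $(f,g)$ on a subset of Euclidean space satisfies
\[
f(\xi)-f(\xi')-g(\xi')\cdot(\xi-\xi')\geq\eps|g(\xi)-g(\xi')|^2
\]
for some $\eps>0$ and all $\xi,\xi'$ in that set. Then it extends to a convex function with Lipschitz gradient. This applies to the jet of $L-c|\cdot|^2$ on $\Gamma$. Adding $c|\cdot|^2$ to the extension, we obtain $F_0\in C^{1,1}$ with $2c\leq D^2F_0\leq C$ that agrees with $L$ to first order on $\Gamma$.

It remains to make $F_0$ smooth. Let $\sigma$ be the distance to $\Gamma$. Then $\sigma^2$ is smooth near $\Gamma$, and its Hessian on $\Gamma$ is twice the normal projection. For a large constant $\Lambda$, the function $F_1:=L+\Lambda\sigma^2$ is therefore smooth and satisfies $2c\leq D^2F_1\leq C$ in a neighbourhood $U$ of $\Gamma$. Moreover $|F_1-F_0|\lesssim\sigma^2$ and $|D(F_1-F_0)|\lesssim\sigma$ in $U$.

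Summing a partition of unity with small coefficients, we find a smooth $\tau>0$ with $\tau,|D\tau|,|D^2\tau|\leq1$ and $\{\sigma\leq\tau\}\subset U$. Let $\eta:=\eta_0(\eps\log(\sigma/\tau))$, where $\eta_0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Then $\sigma|D\eta|+\sigma^2|D^2\eta|\lesssim\eps$. For small $\eps$, the function $F_2:=\eta F_1+(1-\eta)F_0$ satisfies $c\leq D^2F_2\leq C$ and equals $F_1$ near $\Gamma$.

Take a locally finite partition of unity $\{\eta_j\}$ with compact supports, so fine that $F_2$ is smooth near each support that meets $\Gamma$. Put $F:=\sum\eta_jF_{2,j}$, where $F_{2,j}:=F_2$ for these $j$, and $F_{2,j}$ is a mollification of $F_2$ for the others. The difference $D^2F-\sum\eta_jD^2F_{2,j}$ involves only $F_{2,j}-F_2$ and its gradient. It is thus uniformly small if the mollification scales are small enough. Then $F$ is admissible up to a constant factor, and $DF=DL$ on $\Gamma$. Since $|K|=0$,
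\[
\nabla\cdot DF(\nabla u)=\nabla\cdot DL(\nabla u)=0\qquad\text{in }\Rd.
\]
This proves (a). \qed

\bigskip

\noindent{\it Proof of Theorem \ref{t2}.} In Step 1 we cover the singular set of an arbitrary minimizer by copies of a few thin sets. In Step 2 we show that Brownian motion cannot follow such sets, and in Step 3 we conclude. Constants depend only on $d,m,\lambda$. How large $n$ must be may also depend on $u$, the compact set $D'$ below and the path.

\step{Step 1. Templates.} Let $D'$ be a compact subset of the domain of $u$, and let $2^{-n_0}$ be much smaller than its distance to the boundary. Define
\begin{gather*}
h(x,r):=1+\Bigl(\fint_{Q_r(x)}|\nabla u|^2\Bigr)^{\frac12},\qquad H_n(x):=\max_{n_0\leq l\leq n}h(x,2^{-l}),\\
S_n:=\{x\in D':\ e_u(x,2^{-n})>n^{-2}H_n(x)\}.
\end{gather*}
If $x\in D'\setminus S_n$, then $H_{n+1}(x)\leq(1+2^{d/2}n^{-2})H_n(x)$. If this holds for all large $n$, then $H_n(x)$ is bounded and $e_u(x,2^{-n})\to0$. Thus \eqref{crit} gives
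\begin{equation}\label{limsup}
\Sing(u)\cap D'\subset\limsup_nS_n.
\end{equation}
If $u$ is locally Lipschitz, $H_n$ is bounded, and \eqref{crit} gives \eqref{limsup} with $\liminf$ in place of $\limsup$.

Let $n$ be large and $\log_2n\leq j\leq n/3$, and put $\delta:=2^{-j}$, $r:=2^{j-n}$. A \emph{template} is a union $T$ of dyadic cubes of side $\delta$ in $[0,1)^d$, of which at most $n^6(t/\delta)^{d-2}$ lie in any dyadic cube of side $t\in[\delta,1]$. We claim that there is a list of at most $\delta^{-C_1}$ templates such that, for every dyadic cube $P=x_P+r[0,1)^d$,
\begin{equation}\label{list}
S_n\cap P\subset x_P+rT\qquad\text{for some $T$ on the list.}
\end{equation}

For $P$ meeting $S_n$, let $H$ be the power of $2$ with $H/2<h(x_P,r/\delta)\leq H$, and set $v_P:=u(x_P+r\,\cdot)/(rH)$. For large $n$ we have $1\leq H\leq2^{nd}$. For each value of $H$ we apply Step 1 of the previous proof with $q=d+3$, and we pick one element $v$ from each class. Since $n\leq1/\delta$, there are at most $\delta^{-C_1}$ such $v$ in all.

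Let $T(v)$ be the union of the dyadic cubes of side $\delta$ that contain a point $y\in[0,1)^d$ such that, for some power of two $\Lambda\in[2^{-d-1},2^{nd}]$,
\begin{equation}\label{tv}
e_v(y,\delta)\geq\frac{\Lambda}{4n^2},\qquad\Bigl(\fint_{Q_t(y)}|\nabla v|^2\Bigr)^{\frac12}\leq2\Lambda\quad\text{for all dyadic }t\in[\delta,4].
\end{equation}
Let $x=x_P+ry\in S_n\cap P$, and let $v$ represent the class of $v_P$. We have $H_n(x)\geq h(x,2r/\delta)\geq2^{-d-1}H$, so we may choose $\Lambda$ with $\Lambda/2<H_n(x)/H\leq\Lambda$. Then $v_P$ satisfies \eqref{tv} with a factor $2$ to spare. Replacing $v_P$ by $v$ changes the left-hand sides by at most $\delta^3\leq n^{-3}$. Hence $y\in T(v)$, which is \eqref{list}.

To see that $T(v)$ is a template, fix $\Lambda$. Suppose that a dyadic cube of side $t$ contains points $y_1,\dots,y_N$ satisfying \eqref{tv}, in distinct cubes of side $\delta$. The cubes $Q_\delta(y_i)$ have bounded overlap, so Poincar\'e's inequality and \eqref{meyers} give
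\[
N\delta^{d-2}\Lambda^2n^{-4}\lesssim\int_{Q_{2t}(y_1)}|\nabla^2v|^2\lesssim t^{d-2}\Lambda^2.
\]
It remains to sum over the $\lesssim n$ values of $\Lambda$.

\step{Step 2. Occupation times.} Let $\mathcal I_k$ be the family of intervals $[i4^{-k},(i+1)4^{-k})\subset[0,1)$, and let $N_k(Y)$ be the number of them that meet a set $Y$. We claim that almost surely the following holds for every minimizer, all large $n$, all $j$ as above and all $Y\subset[0,1)$:
\begin{equation}\label{rec}
B(Y)\subset S_n\quad\Longrightarrow\quad N_n(Y)\leq n^{2d+10}N_{n-j}(Y)+2^{C_2j},\qquad C_2:=C_1+d+2.
\end{equation}

By L\'evy's modulus of continuity \cite{MP}, almost surely $B(I)$ has diameter at most $k2^{-k}$ for all large $k$ and all $I\in\mathcal I_k$. For a template $T$ and $I\in\mathcal I_{n-j}$, let $T^*$ be the closed $n\delta$-neighbourhood of $T+\Zd$, and set
\[
\tau(I,T):=4^n\,|\{t\in I:\ B_t\in rT^*\}|.
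\]
Summing the Gaussian density over dyadic cubes of side $\approx\sqrt t$ gives $\mathbb P(x+B_t\in T+\Zd)\lesssim n^6\delta^2/t$ for all $x$ and $\delta^2\leq t\leq1$. Up to a null set, $T^*$ is covered by $(2n+1)^d$ translates of $T+\Zd$. By scaling, $\tau(I,T)$ therefore has expectation at most $Cn^{d+7}$, whatever the position of $B$ at the start of $I$. By the strong Markov property, it exceeds $2lCn^{d+7}$ with probability at most $2^{-l}$ for each integer $l$ (Khas'minskii's argument).

Call $I$ \emph{heavy} for $T$ if $\tau(I,T)>n^{d+9}$. For large $n$, this has probability at most $2^{-5n}$ conditionally on the past of $I$. Put $N:=\delta^{-d}$. There are at most $2^N$ templates, so the probability that some template has $N$ heavy intervals is at most $2^N4^{nN}2^{-5nN}\leq2^{-2n}$. By the Borel--Cantelli lemma, almost surely this happens for no $j$ once $n$ is large. Note that this event does not involve $u$.

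The intervals that are heavy for some template on the list then contain at most $\delta^{-C_1-d-2}$ intervals of $\mathcal I_n$. Let $I\in\mathcal I_{n-j}$ be any other interval. The set $B(I)$ meets at most $(n+2)^d$ cubes $P$. If $J\in\mathcal I_n$, $J\subset I$ and $B(J)$ meets $S_n\cap P$, then $B(J)\subset rT^*$ for the template in \eqref{list}. For each $P$ there are at most $\tau(I,T)\leq n^{d+9}$ such $J$. This proves \eqref{rec}.

\step{Step 3. Conclusion.} By countable exhaustion it suffices to treat $\Sing(u)\cap D'$. We apply \eqref{rec} with $Y=\{t:B_t\in S_n\}$ and $j=\lfloor n/C_2\rfloor$. It shows that $Z\cap S_n$ is covered by $\lesssim n^{2d+10}2^{n(2-2/C_2)}$ sets of diameter at most $n2^{-n}$. With \eqref{limsup}, this gives (a) with $\eps=2/C_2$.

If $u$ is locally Lipschitz, take $Y=\{t:B_t\in\bigcap_{n\geq n_1}S_n\}$ and $j=\lfloor\eta n\rfloor$ with $\eta$ small. By \eqref{rec}, the number $\beta:=\limsup n^{-1}\log_2N_n(Y)$ satisfies $\beta\leq\max\{(1-\eta)\beta,C_2\eta\}$. Hence $\beta=0$, and $Z\cap\liminf S_n$ has Hausdorff dimension zero.

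For (b), let $Y_0$ be the set of all sums $\sum_{i\geq1}\epsilon_i4^{-\lceil i^{4/3}\rceil}$ with $\epsilon_i\in\{0,1\}$. Let $K:=B(Y_0)$, and let $\mu$ be the image on $K$ of the law of independent fair digits $\epsilon_i$. We have $N_n(Y_0)=2^{\lfloor n^{3/4}\rfloor}$, so $K$ has Minkowski dimension zero. All intervals of $\mathcal I_n$ that meet $Y_0$ carry the same mass. Thus \eqref{rec}, with $Y=\{t\in Y_0:B_t\in S_n\}$ and $j=\lceil\sqrt n\rceil$, gives
\[
\mu(S_n)\lesssim n^{2d+10}2^{-cn^{1/4}}+2^{C_2\sqrt n-n^{3/4}}.
\]
This is summable, and (b) follows from \eqref{limsup}. \qed

\bigskip

\noindent{\it Proof of Theorem \ref{t3}.} The bound on the dimension is necessary in (a) by \cite[Theorem 1]{GO}. It is necessary in (b) by the theorem of Giusti and Miranda \cite{GM} combined with higher integrability of the gradient; see \cite{Gia}. For sufficiency, Steps 1 and 2 produce solutions whose gradient dominates a given function. Step 3 adapts them to $E$, and Step 4 excludes a Green function.

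\step{Step 1. A divergence inequality.} Here constants depend only on $d$. Let $S\subset[0,1]^d$ have measure $|S|<\eps\leq\frac12$. We claim that there is a Lipschitz vector field $X$, compactly supported in $(-1,2)^d$, with
\begin{equation}\label{div}
|\nabla X|\lesssim\log\tfrac1\eps,\qquad\nabla\cdot X\geq1_S-C\eps,
\end{equation}
and that $X$ can be taken smooth if $S$ is compact. We may enlarge $S$ to an open subset of $(-\frac12,\frac32)^d$ of measure less than $\eps$. The last assertion then follows by mollification.

We first find $X$ on the torus $\mathbb T=[-2,3)^d$, with $|\nabla X|\leq\Lambda:=C\log\frac1\eps$ and $\nabla\cdot X\geq1_S-2\eps$. The functions lying below the divergence of some field with $|\nabla X|\leq\Lambda$ form a convex, weak-$*$ closed subset of $L^\infty(\mathbb T)$. If it does not contain $1_S-2\eps$, the Hahn--Banach theorem gives $h\geq0$ of mean one with
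\begin{equation}\label{HB}
\int_Sh>2\eps|\mathbb T|+\Lambda N,\qquad N:=\sup\Bigl\{\int h\,\nabla\cdot X:\ |\nabla X|\leq1\Bigr\}.
\end{equation}
A second application gives a matrix-valued measure $T$ of mass at most $N$ with $\nabla h=\nabla\cdot T$. We mollify $h$ and $T$, keeping the inequality in \eqref{HB}. Then $h-1=\Delta^{-1}\nabla\cdot\nabla\cdot T$, and the Calder\'on--Zygmund weak-$L^1$ estimate gives $|\{|h-1|>t\}|\leq CN/t$. Since $h\geq0$,
\[
\int(h-1)_+=\int(1-h)_+\leq\int_0^1\min\{|\mathbb T|,CN/t\}\,dt\leq\eps|\mathbb T|+CN\log\tfrac1\eps.
\]
As $\int_Sh\leq\eps+\int(h-1)_+$, this contradicts \eqref{HB} if the constant in $\Lambda$ is large.

To localize, assume $X(0)=0$, and note that $\int_{\mathbb T}|\nabla\cdot X|=2\int_{\mathbb T}(\nabla\cdot X)_-\lesssim\eps$. Let $\chi$ be a cut-off function for $[-\frac12,\frac32]^d$ in $(-1,2)^d$. The function $f_0:=X\cdot\nabla\chi$ has Lipschitz constant $\lesssim\Lambda$, and $|\int f_0|=|\int\chi\,\nabla\cdot X|\lesssim\eps$. With $\eta\in C^\infty_0(0,1)$ of integral one, set
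\[
f_i:=\eta(x_i)\int f_{i-1}\,dx_i,\qquad Y_i:=\int_{-\infty}^{x_i}(f_{i-1}-f_i)\,dx_i,\qquad i=1,\dots,d.
\]
Then $Y$ is compactly supported in $(-1,2)^d$, with $|\nabla Y|\lesssim\Lambda$ and $\nabla\cdot Y=f_0-f_d$, and $|f_d|\lesssim\eps$. The field $\chi X-Y$ satisfies \eqref{div}.

We also fix a matrix field $\Phi\in C_0^\infty((-2,3)^d)$ with divergence-free rows that is the identity on $(-1,2)^d$. For its $i$-th row one may take $\partial_j(\tilde\chi x_j)e_i-\partial_i(\tilde\chi x_j)e_j$, with $j\neq i$ and a cut-off function $\tilde\chi$. Then $\Phi\cdot\nabla X=\nabla\cdot X$.

\step{Step 2. Solutions with large gradient.} Let $p>2$, $0\leq g\in L^p(\Rd)$, and let $v\in H^1_{loc}(\Rd)$ be a function with $|\nabla v|\leq g$. We claim that there are an admissible $a$ and an $a$-harmonic $u\in H^1_{loc}(\Rd;\R^{m(d)})$, whose components include $x_1,\dots,x_d$ and $v$, such that
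\begin{equation}\label{large}
|\nabla u|\approx\omega:=1+(\M g^p)^{1/p}.
\end{equation}
The constants depend on $d$ and $p$. Moreover, suppose that $g$ is continuous and $v$ is smooth outside a closed null set $E$. Then $a$ and $u$ can be taken smooth outside $E$.

For a large $\Theta$ and $k\geq0$, let $\Omega_k:=\{\M g^p>\Theta^{pk}\}$, so that $|\Omega_k|\leq C\Theta^{-pk}\|g\|_p^p$. We decompose $\Omega_k$ into Whitney cubes $P$ with $5P\subset\Omega_k$ and $CP\not\subset\Omega_k$. We colour them with $N(d)$ colours, so that the cubes $5P$ of one colour are disjoint. Since $CP$ contains a point where $\M g^p\leq\Theta^{pk}$, the weak-type maximal estimate gives
\[
|\bar P\cap\{\M g^p\geq\Theta^{p(k+1)}\}|\leq C\Theta^{-p}|P|.
\]
For each $P$ that meets $\Omega_{k+1}$, we rescale Step 1 to $P$ and apply it to $S=P\cap\Omega_{k+1}$. This gives fields $X_P$ and $\Phi_P$. Let $U_k$ and $\sigma_k$ have one block for each colour, equal to $\sum X_P$ and $\sum\Phi_P$ over the cubes of that colour. Then $\nabla\cdot\sigma_k=0$ and
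\[
\sigma_k\cdot\nabla U_k\geq1_{\Omega_{k+1}}-C\Theta^{-p}1_{\Omega_k},\qquad|\sigma_k|+|\nabla U_k|\leq C\log\Theta\;1_{\Omega_k}.
\]
We define
\[
u:=\Bigl(x,\ v,\ \Bigl(\sum_{k\equiv i\bmod3}\Theta^kU_k\Bigr)_{i=0,1,2}\Bigr),\qquad
\sigma:=\Bigl(\mathrm{id},\ 0,\ \Bigl(\sum_{k\equiv i\bmod3}\Theta^k\sigma_k\Bigr)_{i=0,1,2}\Bigr).
\]
Since $p>2$, the series converge in $H^1$ and $L^2$ respectively, and $\nabla\cdot\sigma=0$. On $\Omega_k\setminus\Omega_{k+1}$ with $k\geq1$, we have for large $\Theta$
\[
\sigma\cdot\nabla u\geq\tfrac12\Theta^{2k-2}-C\Theta^{2k-p}-C\Theta^{2k-3}\log^2\Theta\geq\tfrac14\Theta^{2k-2}.
\]
The three terms come from level $k-1$, from level $k$, and from the pairs of different levels in one block. Outside $\Omega_1$ we have $\sigma\cdot\nabla u\geq d-C\Theta^{-p}\geq1$. With $\Theta$ now fixed, it follows that $\sigma\cdot\nabla u\approx|\sigma|^2\approx|\nabla u|^2\approx\omega^2$. Therefore
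\[
a:=\mathrm{id}-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}+\frac{\sigma\otimes\sigma}{\sigma\cdot\nabla u}
\]
is symmetric, bounded and uniformly positive, and $a\nabla u=\sigma$. A constant multiple of $a$ is admissible.

Under the additional assumptions, $\M g^p$ is continuous outside $E$. The closure of $P\cap\Omega_{k+1}$ then obeys the same measure bound, so $X_P$ can be taken smooth. Near a point $x\notin E$ only finitely many levels $k$ occur. For each of them, either $x\in\Omega_k$ or a neighbourhood of $x$ misses $\Omega_{k+1}$. In both cases only finitely many of the cubes $5P$ in use come close to $x$. Thus $u$, $\sigma$ and $a$ are smooth outside $E$.

\step{Step 3. Choice of $v$.} Let $\dim_HE<s<d-p$ with $p>2$; constants may now depend on $s$ as well. For each $i\geq1$, cover $E$ by dyadic cubes meeting $E$ such that the $s$-th powers of their sides sum to at most $2^{-i}$. The family of all these cubes has at most $2^{ks}$ members of side $2^{-k}$. Each point of $E$ lies in infinitely many of them.

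Let $k_0:=1$ and $k_{i+1}:=4^{k_i}$. We split the family in two, according to the parity of the index $i$ with $k_i\leq k<k_{i+1}$. For each subfamily, set $v:=\sum\phi_P$ and $g:=\sum|\nabla\phi_P|$, where $\phi_P\geq0$ is a standard cut-off function in $2P$, equal to $1$ near $\bar P$. The cubes of side $2^{-k}$ contribute $\lesssim2^k$ to $\|g\|_\infty$ and $\lesssim2^{-\eps k}$ to $\|g\|_p$, where $\eps:=(d-p-s)/p>0$. We apply Step 2 to each subfamily, and let $a$ be the direct sum of the two tensor fields.

Let $y\in E$. It lies in infinitely many cubes of one of the subfamilies. Let $u$ be the corresponding solution, extended by zero in the other summand. Its component $v$ satisfies $v(x)\to\infty$ as $x\to y$. We claim that in addition
\begin{equation}\label{dips}
\sum_{k\geq1}\Bigl(\fint_{Q_{2^{-k}}(y)}|\nabla u|^2\Bigr)^{-\frac12}=\infty.
\end{equation}
Indeed, for $i$ of the other parity we have $g=g'+g''$ with $\|g'\|_\infty\lesssim2^{k_i}$ and $\|g''\|_p\lesssim2^{-\eps k_{i+1}}$. Since $2<p$, the weak-type maximal estimate gives
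\[
\Bigl(\fint_{Q_{2^{-k}}(y)}\omega^2\Bigr)^{\frac12}\lesssim2^{k_i}+2^{kd/p}\|g''\|_p\lesssim2^{k_i}\qquad\text{for }k\leq\eps k_{i+1}/d.
\]
By \eqref{large}, the sum in \eqref{dips} is $\gtrsim k_{i+1}2^{-k_i}=2^{k_i}$ for all large such $i$.

\step{Step 4. Non-existence of the Green function.} Suppose that there is a local Green function with pole $y$, and let $G$ now denote its column corresponding to the component $v$. Let $\chi_r$ be a cut-off function for $Q_{r/2}(y)$ in $Q_r(y)$, and consider
\[
J:=\int(u\otimes\nabla\chi_r)\cdot a\nabla G-\int(G\otimes\nabla\chi_r)\cdot a\nabla u.
\]
This number is the same for all small $r$. To see this, test the equation for $G$ with $(\chi_r-\chi_{r'})u$ and the equation for $u$ with $(\chi_r-\chi_{r'})G$, and use the symmetry of $a$.

Subtracting a constant from $G$ does not change the second integral. Subtracting from $u$ its mean on $Q_r(y)$ lowers the first by $\fint_{Q_r(y)}v$. Thus, by Poincar\'e's inequality, with all cubes centered at $y$,
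\[
\Bigl|J-\fint_{Q_r}v\Bigr|\lesssim\|\nabla u\|_{L^2(Q_r)}\|\nabla G\|_{L^2(Q_r\setminus Q_{r/2})}\lesssim\Bigl(\fint_{Q_r}|\nabla u|^2\Bigr)^{\frac12}\int_{Q_{2r}\setminus Q_{r/4}}|\nabla G|.
\]
The last step is the standard $L^1$--$L^2$ reverse H\"older inequality for gradients of $a$-harmonic maps. The left-hand side tends to infinity as $r\downarrow0$. Taking $r=2^{-k}$ and summing, we find that $\nabla G\in L^1$ contradicts \eqref{dips}. Hence $E\subset\Sigma(a)$.

Now let $E$ be closed. The sums in Step 3 are locally finite outside $E$, so $a$ is smooth there and local Green functions exist \cite{DM}. Hence $\Sigma(a)=E$, which completes the proof of (a).

For (b), let $u$ be the pair of the two solutions. It is smooth outside $E$, and $|u(x)|\to\infty$ as $x$ approaches any point of $E$. Thus its singular set is $E$. Let $\pi:\R^m\to\Rd$ be the coordinate projection with $\pi(u(x))=x$. The set $u(\Rd\setminus E)$ is closed and disjoint from $\pi^{-1}(E)$. So there is a smooth $\eta:\R^m\to[0,1]$ that equals $1$ on the first set and vanishes near the second. The field
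\[
b(z):=\eta(z)\,a(\pi z)+(1-\eta(z))\,\mathrm{id}
\]
is smooth, obeys the bounds \eqref{ell}, and satisfies $b(u)=a$ almost everywhere. \qed

\end{document}
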